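\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title[Prandtl equations]{Global well-posedness and asymptotic stability\\ for the Prandtl equations in Sobolev space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Prandtl equations on the half plane around a monotonic shear flow whose vorticity decays like $y^{-k}$, $k>1$. Xu and Zhang showed that small perturbations in weighted Sobolev space live for a long time. We prove that every such perturbation which keeps the initial velocity strictly monotonic, whatever its size, gives a global solution, and that this solution converges to the shear flow in $H^m$. The rate is $t^{-3/4}$ for $k>2$, and we determine the optimal decay exponent for every $k>1$. We also prove a Lipschitz stability estimate with the optimal dependence on time, and find the threshold at which a loss of weight becomes unavoidable.
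\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the large time behavior of the two-dimensional Prandtl equations with a uniform outer flow,
\begin{equation}\label{prandtl}
\begin{cases}
\p_tu+u\p_xu+v\p_yu=\p_y^2u,\qquad t>0,\ (x,y)\in\R^2_+=\R\times(0,\infty),\\
\p_xu+\p_yv=0,\\
u|_{y=0}=v|_{y=0}=0,\quad \lim_{y\to\infty}u=1,\quad u|_{t=0}=u_0.
\end{cases}
\end{equation}

Under the monotonicity condition $\p_yu_0>0$, local solutions were constructed by Oleinik with the Crocco transformation \cite{OS}, and by Alexandre--Wang--Xu--Yang \cite{AWXY} and Masmoudi--Wong \cite{MW} with energy methods. Without it the linearized problem can be ill-posed in Sobolev spaces \cite{GD}. Xu and Zhang \cite{XZ} proved that a perturbation of size $\delta$ of a monotonic shear flow has a life span at least of order $\log(1/\delta)$.

Two groups of global results are close to ours. The first treats large monotonic data with a prescribed inflow at $x=0$. Xin and Zhang \cite{XinZ} constructed global weak solutions, and Xin, Zhang and Zhao \cite{XZZ} proved their uniqueness and interior regularity. Jia, Lei and Yuan \cite{JLY} recently proved regularity up to the wall and obtained global classical solutions. They allow Gaussian and exponential tails, and algebraic tails $\p_yu_0\approx y^{-k}$ with $k\ge3$. The bounds in their existence theorem depend on the lengths of the intervals in $t$ and $x$. For the stability of steady solutions with inflow, see \cite{GWZ}.

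The second group treats small data on the half plane. Paicu and Zhang \cite{PZ} obtained global analytic solutions. In Sobolev spaces, Liu and Zhang \cite{LZ} proved the global stability of monotonic shear flows which decay fast enough in time. They need an external force, and observe that such shear flows do not exist without one. A related compressible problem is studied in \cite{QL}.

We return here to the unforced setting of \cite{XZ}. We remove the restrictions on the time and on the size of the data, and determine how fast the perturbation decays. For $\lambda\in\R$ we use the norms
\[
\|f\|_{H^n_\lambda}^2=\sum_{i+l\le n}\int_{\R^2_+}\jb y^{2\lambda+2l}|\p_x^i\p_y^lf|^2\,dxdy,\qquad
\|f\|_{X^n_\lambda}=\|f\|_{H^n_\lambda}+\|\p_yf\|_{H^n_{\lambda+1}} .
\]
Thus $H^{n+1}_\lambda\subset X^n_\lambda$. We write $L^2_\lambda=H^0_\lambda$, and $H^n$ for the space without weights.

\smallskip\noindent{\bf Initial data.} Fix $k>1$ and an even integer $m\ge6$. As in \cite{XZ}, the shear flow $u^s(t,y)$ solves the heat equation with $u^s|_{y=0}=0$, and its initial value satisfies
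\begin{equation}\label{shear}
\begin{cases}
u^s_0\in C^{m+4}([0,\infty)),\quad u^s_0(\infty)=1,\quad \p_y^{2j}u_0^s(0)=0\quad(0\le 2j\le m+4),\\
\p_yu^s_0\ge c\jb y^{-k},\qquad |\p_y^ju_0^s|\le C\jb y^{1-k-j}\quad(1\le j\le m+4).
\end{cases}
\end{equation}
Let $\lambda>\max\{0,k-\frac32\}$. We call $u_0=u^s_0+\tilde u_0$ \emph{admissible with weight $\lambda$} if
\begin{itemize}
\item $\tilde u_0\in X^m_\lambda$, and $\p_yu_0(x,y)>0$ for all $x\in\R$, $y\ge0$;
\item the compatibility conditions hold up to order $m$: the functions $\p_t^ju|_{t=0}$, $0\le 2j\le m$, computed from the equations, vanish at $y=0$.
\end{itemize}
By the Sobolev embedding (Appendix \ref{appA}), $\jb y^k\p_y\tilde u_0\to0$ as $|x|+y\to\infty$. So there is $M$ such that
\[
\|\tilde u_0\|_{X^m_\lambda}\le M,\qquad \p_yu_0\ge M^{-1}\jb y^{-k}.
\]
Our constants depend on the perturbations only through $M$. For $s\ge1$ and $t\ge0$ put
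\[
\theta_\lambda(s)=\begin{cases}1,&\lambda<3/2,\\ (1+\log s)^{1/2},&\lambda=3/2,\\ s^{\lambda/2-3/4},&\lambda>3/2,\end{cases}
\qquad d_\lambda(t)=(1+t)^{-\lambda/2}\theta_\lambda(1+t).
\]

\begin{theorem}\label{thm1}
Let $\max\{0,k-\frac32\}<\lambda<k-\frac12$ and let $u_0$ be admissible with weight $\lambda$. Then \eqref{prandtl} has a unique solution with $u-u^s\in L^\infty_{\rm loc}([0,\infty);X^m_\lambda)$. It is monotonic, and for some $\kappa>0$
\begin{equation}\label{ratio}
|\log(\p_yu/\p_yu^s)|\le C(1+t)^{-\kappa}\quad\text{on }[0,\infty)\times\R^2_+ .
\end{equation}
Two such solutions satisfy, for all $T>0$ and $t\ge0$,
\begin{align}
\|u^1-u^2\|_{L^\infty([0,T];X^{m-2}_\lambda)}&\le C_T\|u_0^1-u_0^2\|_{X^{m-2}_\lambda},\label{stabT}\\
\big\|(1+t+y^2)^{\lambda/2}(u^1-u^2)(t)\big\|_{L^2}&\le C\,\theta_\lambda(1+t)\,\|u_0^1-u_0^2\|_{X^0_\lambda}.\label{stab}
\end{align}
\end{theorem}

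In particular $\|(u^1-u^2)(t)\|_{L^2}=O(d_\lambda(t))$. Data with a larger weight have a global solution by Theorem \ref{thm1}, and for them we obtain convergence of all derivatives up to order $m$.

\begin{theorem}\label{thm2}
Let $u_0$ be admissible with weight $\lambda>k-\frac12$. Let $\gamma=\frac34$ if $k>2$, and let $0<\gamma<\min\{\frac\lambda2,\frac34\}$ if $1<k\le2$. Then
\[
\|(u-u^s)(t)\|_{H^m}\le C(1+t)^{-\gamma}\|\tilde u_0\|_{X^m_\lambda},\qquad t\ge0 .
\]
\end{theorem}

The decay exponents and the upper bound on $\lambda$ in Theorem \ref{thm1} cannot be improved, even for small data.

\begin{theorem}\label{thm3}
{\rm(i)} Let $\lambda>\max\{0,k-\frac32\}$, $\delta>0$, and let $\varphi(t)>0$ tend to $0$ as $t\to\infty$. There is an admissible datum with $\|\tilde u_0\|_{H^{m+3}_\lambda}\le\delta$ such that
\[
\limsup_{t\to\infty}\frac{\|(u-u^s)(t)\|_{L^2}}{\varphi(t)\,d_\lambda(t)}=\infty .
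\]
{\rm(ii)} If $\tilde u_0\in C_c^\infty(\R^2_+)$, $\p_yu_0>0$ and $\int_0^\infty\tilde u_0\,dy\not\equiv0$, then $(u-u^s)(t)\notin L^2_{k-1/2}$ for all small $t>0$.
\end{theorem}

\begin{remark}\leavevmode
\begin{itemize}
\item[1.] The data of \cite[Theorem 1.1]{XZ} lie in $H^{m+3}_{k+\nu}$, $-\frac12<\nu<0$, and are small depending on $T$. The solution there has a weight in $(k-1,k-\frac12)$, and is stable in $H^{m-3}$ with that weight. Theorem \ref{thm1} contains this result. Theorem \ref{thm2} applies to all such data, with smallness replaced by $\p_yu_0>0$.
\item[2.] Theorem \ref{thm1} loses neither derivatives nor weight between the datum and the solution. By Theorem \ref{thm3}(ii), the loss of weight in \cite{XZ} really occurs.
\item[3.] The pointwise regularity estimate at the wall, Lemma \ref{grad}, is a special case of the theory in \cite{JLY}. We include a short proof. The new points are the global theory in these spaces for all $k>1$ and, above all, the estimates as $t\to\infty$.
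\item[4.] The rates in \eqref{stab}, and in Theorem \ref{thm2} for $k>2$, are exactly optimal. For $k\le2$, Theorems \ref{thm2} and \ref{thm3} determine the critical exponent, but we do not prove the estimate at the endpoint.
\end{itemize}
\end{remark}

Section \ref{sec2} describes the method and studies the shear flow. Section \ref{sec3} transforms the equations, and Section \ref{sec4} gives pointwise estimates which are uniform in time. Theorem \ref{thm1} is proved in Sections \ref{sec5} and \ref{sec6}, and Theorems \ref{thm2} and \ref{thm3} in Section \ref{sec7}.

\smallskip\noindent{\bf Notations:} $\|\cdot\|$ is the $L^2$ norm and $\p_z^{-1}f=\int_0^zf$. Positive constants $c,C$ are independent of time unless we work on a fixed bounded interval, and $A\approx B$ means $cB\le A\le CB$. We put
\begin{gather*}
U(t,z)=u^s(t,z),\qquad \omega=U_z,\qquad \beta=\omega_z/\omega,\qquad \cG_t(z)=(4\pi t)^{-1/2}e^{-z^2/4t},\\
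\tau=1+t,\qquad \tau_s=1+s,\qquad L=\log(e+t),\qquad r=(\tau+z^2)^{1/2}.
\end{gather*}

\section{Preliminary}\label{sec2}

\noindent{\bf Difficulties and our approach.} The loss of an $x$-derivative caused by $v\p_yu$ disappears when each level line of $u$ is labelled by the height $z$ of the corresponding level line of $u^s$. This is the Crocco transformation, normalized by the shear flow. It gives a quasilinear equation in divergence form.

For large time, the energy inequality for this equation has a coefficient of size $L^2/\tau$, which is not integrable. The reason is that $\omega$ is Gaussian for $z\ll\sqrt{t\log t}$ and algebraic for $z\gg\sqrt{t\log t}$, with a sharp transition in between. We therefore proceed in three steps. Comparison with shear flows and a local regularity estimate show that the nonlinear terms become small like a power of $t$, whatever the size of the data. Kato's inequality then reduces the linearized equation to the Dirichlet heat equation. Finally, for $k<2$ the best rate depends on a cancellation which Kato's inequality ignores. We recover it by a change of shear flow at low frequency and by enhanced dissipation at high frequency.

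\smallskip\noindent{\bf Analysis of shear flow.}

\begin{lemma}\label{lemshear}
We have $\omega\approx\jb z^{-k}$ on bounded time intervals, and $\omega\approx\cG_t(z)+r^{-k}$ for $t\ge1$. For all $t\ge0$ and $0\le z\le z'$,
\begin{gather}
(r^k\omega)(t,z')\le C(r^k\omega)(t,z),\qquad 1-U\le Cr\omega,\label{mono}\\
|\p_z^j\omega|\le C(L/r)^j\omega,\qquad 0\le j\le m+3.\label{logder}
\end{gather}
In particular $|\p_z^j\beta|\le C(L/r)^{j+1}$ for $j\le m+2$. Also $\beta|_{z=0}=0$.
\end{lemma}

\begin{proof}
We have $\omega=\cG_t*\omega_0$, where the even extension $\omega_0$ of $\p_yu_0^s$ is $C^{m+3}$. On bounded time intervals the assertions follow from Peetre's inequality. Let $t\ge1$. In the convolution, the regions $|z'|\le1$ and $|z'-z|\le\sqrt t$ give $\omega\ge c\,\cG_t(z)$ and $\omega\ge cr^{-k}$. We claim that
\begin{equation}\label{upper}
|\p_z^j\omega|\le C(r/t)^j\cG_t(z)+Cr^{-k-j}.
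\end{equation}
For $z\le2\sqrt t$ this holds because $\omega_0\in L^1$. For $z\ge2\sqrt t$, split $\omega_0$ smoothly into parts supported in $|z'|\ge z/4$ and in $|z'|\le z/2$. The first contributes $O(z^{-k-j})$. For the second we differentiate the kernel, which costs a factor $C(z/t)^j$. If $|z'|\le t/z$, then $\cG_t(z-z')\le C\cG_t(z)$. The remaining $z'$ contribute at most
\[
C(z/t)^j\,t^{-1/2}e^{-z^2/16t}(t/z)^{1-k}\le Cz^{-k-j}.
\]
This proves \eqref{upper} and the equivalent for $\omega$. Now $(r^2/t)^j\cG_t$ is bounded by $CL^j\cG_t$ when $z^2\le8ktL$, and by $Cr^{-k}$ otherwise. This gives \eqref{logder}. The first inequality of \eqref{mono} follows from $r^k\omega\approx1+r^k\cG_t$, and the second follows by integration.
\end{proof}

We shall use the time dependent norms
\[
\|f\|_\lambda=\|r^{\lambda+1}\omega f\|,\qquad |h|_\lambda=\|r^\lambda h\|+\|r^{\lambda+1}h_z\|.
\]
Let $h=\omega\p_z^{-1}f$. Then $\omega f=h_z-\beta h$, and $|h|\le Cr^{-k}\p_z^{-1}(r^k\omega|f|)$ by \eqref{mono}. Hardy's inequality \eqref{hardy} therefore gives, for $\lambda<k-\frac12$,
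\begin{equation}\label{fh}
\|r^\lambda h\|\le C\|f\|_\lambda,\qquad |h|_\lambda\le CL\|f\|_\lambda,\qquad \|f\|_\lambda\le CL|h|_\lambda .
\end{equation}

\section{Transformation of the equations}\label{sec3}

For a monotonic $u$, define $Y,P,J,q$ by
\[
u(t,x,Y(t,x,z))=U(t,z),\qquad P=Y-z,\qquad J=Y_z=1+q .
\]
Then $P=\p_z^{-1}q$, and at $y=Y$ we have
\[
u_y=\frac\omega J,\quad \frac{u_x}{u_y}=-P_x,\quad \frac{u_t}{u_y}=\beta J-P_t,\quad \frac{u_{yy}}{u_y}=\frac\beta J-\frac{q_z}{J^2},\quad v=\p_z^{-1}(\omega P_x).
\]
So \eqref{prandtl} is equivalent to
\begin{equation}\label{Peq}
P_t+\p_z^{-1}(Uq_x)=J^{-2}q_z+\beta(J-J^{-1}),
\end{equation}
that is, to
\begin{equation}\label{qeq}
q_t+Uq_x=\p_z\big(J^{-2}q_z+\beta(J-J^{-1})\big),\qquad q_z|_{z=0}=0 .
\end{equation}
The difference $f=q^1-q^2$ of two solutions satisfies
\begin{equation}\label{diff}
f_t+Uf_x=\p_z(af_z+bf),\qquad f_z|_{z=0}=0,
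\end{equation}
with $a=(J^1J^2)^{-1}$ and $b=a_z+\beta(1+a)$.

\begin{lemma}\label{change}
Let $\lambda>\max\{0,k-\frac32\}$ and $\mu=\lambda+1-k$, and fix $t$ in a bounded interval.

{\rm(i)} If $u-U\in X^m_\lambda$, $u|_{y=0}=0$ and $\inf\jb y^ku_y>0$, then $\inf J>0$ and $\|q\|_{H^m_\mu}\le C\|u-U\|_{X^m_\lambda}$. If $\mu>\frac12$, then $\int_0^\infty q\,dz=0$.

{\rm(ii)} If $\mu<\frac12$, every $q\in H^m_\mu$ with $\inf J>0$ comes from such a $u$, and
$\|q^1-q^2\|_{H^n_\mu}\approx\|u^1-u^2\|_{X^n_\lambda}$ for $0\le n\le m-1$.

The bounds are uniform when the norms of order $m$ and the reciprocals of the infima are bounded.
\end{lemma}

\begin{proof}
Write $u=U(y+Q)$, so that $y\mapsto y+Q$ is the inverse of $Y$. In both cases $\jb{y+Q}\approx\jb y$, and $u_y=\omega(y+Q)(1+Q_y)$ with $1+Q_y\approx1$. By Lemma \ref{lemshear}, each of the pairs
\[
\big(\jb y^{k-1}(u-U),\ \jb y^k(u-U)_y\big),\qquad \big(\jb y^{-1}Q,\ Q_y\big)
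\]
is a function of the other and of $\zeta=\log(1+y)$. These functions vanish at $(0,0)$ and have bounded derivatives up to order $m+2$ on the relevant range. Thus $u-U\in X^m_\lambda$ if and only if $Q\in X^m_{\mu-1}$, with Lipschitz dependence in both directions at each order $n\le m$.

In the coordinates $(x,\zeta)$, the map $y\mapsto y+Q$ is bi-Lipschitz and differs from the identity by an element of $H^m_\mu\subset H^m(dxd\zeta)$. By the chain rule and \eqref{prod}, composition with such a map is bounded on $H^n_\mu$ for $n\le m$, and the inverse map is of the same kind. Since
\[
P=-Q\circ Y,\qquad q=-\big(Q_y/(1+Q_y)\big)\circ Y,
\]
and symmetrically, $Q\in X^m_{\mu-1}$ if and only if $P\in X^m_{\mu-1}$. For differences we use
\[
(P^1-P^2)\int_0^1(1+Q^2_y)\circ\big(sY^1+(1-s)Y^2\big)\,ds=-(Q^1-Q^2)\circ Y^1
\]
and the mean value formula for $Q^2_y\circ Y^1-Q^2_y\circ Y^2$. The latter costs one derivative, so the correspondence is Lipschitz in $X^n_{\mu-1}$ for $n\le m-1$.

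If $\mu<\frac12$, then $\|P\|_{X^n_{\mu-1}}\approx\|q\|_{H^n_\mu}$ by \eqref{hardy}. If $\mu>\frac12$, then $P(\cdot,z)$ has a limit in $L^2_x$ as $z\to\infty$, and this limit is zero since $P\in L^2_{\mu-1}$.
\end{proof}

\noindent{\bf Compatibility conditions and local solutions.} Let $q_j$ be the value of $\p_t^jq$ at $t=0$, computed from \eqref{qeq}. The compatibility conditions on $u_0$ say that the formal Taylor coefficients in $t$ of $P|_{z=0}$ vanish up to order $m/2$. By \eqref{Peq} at $z=0$, they become
\begin{equation}\label{compat}
\p_zq_j|_{z=0}=0,\qquad 0\le2j\le m-2 .
\end{equation}
Put $\Gamma^\alpha=\p_t^j\p_x^i(z\p_z)^l$, and call $|\alpha|=2j+i+l$ its order. Let
\[
\tn f_n=\sum_{2j\le n}\|\p_t^jf\|_{H^{n-2j}_\mu},\qquad E_n(f)=\sum_{|\alpha|\le n}\|\Gamma^\alpha f\|_{L^2_\mu}^2 .
\]

\begin{proposition}\label{local}
Let $\mu>-\frac12$, and let $q_0\in H^m_\mu$ satisfy \eqref{compat} and $\inf(1+q_0)>0$. Then \eqref{qeq} has a unique solution on some interval $[0,T_1]$ with $\tn q_m+J^{-1}\le C$ and $\p_z\Gamma^\alpha q\in L^2([0,T_1];L^2_\mu)$ for $|\alpha|\le m$. Here $T_1$ and $C$ depend only on a bound for $\|q_0\|_{H^m_\mu}+\sup(1+q_0)^{-1}$, and the initial time may vary in a bounded set. On any bounded interval where two solutions have these properties,
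\[
\|(q^1-q^2)(t)\|_{H^{m-2}_\mu}\le C\|q_0^1-q_0^2\|_{H^{m-2}_\mu}.
\]
\end{proposition}

The proof is in Appendix \ref{appB}. As $m\ge6$, the derivatives $\p_t^j\p_x^i\p_z^lq$ with $2j+i+l\le4$ are bounded and continuous up to the boundary.

\section{Uniform estimate}\label{sec4}

Let $[0,T^*)$ be the maximal interval of existence of the solution in Proposition \ref{local}.

\begin{proposition}\label{unif}
There are $\kappa\in(0,\frac12)$ and constants independent of $T^*$ such that
\begin{equation}\label{point}
J\approx1,\qquad |q_{zz}|\le C,\qquad L|q|+\tau^{1/2}|q_z|\le C\tau^{-\kappa}\qquad\text{on }[0,T^*)\times\R^2_+ .
\end{equation}
\end{proposition}

The proof uses three lemmas. Put $\kappa_0=\min\{\mu+\frac12,\frac12\}$.

\begin{lemma}\label{compare}
We have $J\approx1$ and $|q|\le CL\tau^{-\kappa_0/4}$.
\end{lemma}

\begin{proof}
By the Sobolev embedding, $J|_{t=0}$ lies between $J_0^\pm=\exp(\pm K\jb z^{-\kappa_0})$ for some $K$. The profiles $u_0^\pm$ corresponding to $J_0^\pm$ satisfy \eqref{shear}. They generate shear flows $u^\pm$, hence solutions $J^\pm-1$ of \eqref{qeq}. By Lemma \ref{lemshear}, on bounded time intervals $J^\pm\approx1$ and $J^\pm$ has bounded derivatives of order at most two. The maximum principle for \eqref{diff} gives $J^-\le J\le J^+$. It remains to estimate $J^\pm$ for large $t$.

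The even extension $g$ of $\p_yu_0^\pm-\omega_0$ has integral zero, and $|g|\le C\jb y^{-\kappa_0}\omega_0$. Let $g_1$ be its restriction to $|y|\le t^{1/4}$. Then
\[
|\cG_t*(g-g_1)|\le Ct^{-\kappa_0/4}\omega,\qquad \Big|\int g_1\Big|\le Ct^{-\kappa_0/4}.
\]
For $y\le t^{5/8}$ and $|y'|\le t^{1/4}$ we have $\cG_t(y-y')=\cG_t(y)(1+O(t^{-1/8}))$. For $y\ge t^{5/8}$ we have $|\cG_t*g_1|\le Ce^{-y^2/16t}\le Ct^{-1}y^{-k}$. Hence $u_y^\pm=\omega(1+O(t^{-\kappa_0/4}))$, and by integration $1-u^\pm=(1-U)(1+O(t^{-\kappa_0/4}))$.

Evaluate the last identity at $y=Y^\pm(t,z)$, where $u^\pm=U(t,z)$. By \eqref{mono} and \eqref{logder}, $|\beta|\le CL\omega/(1-U)$, so
\[
\Big|\log\frac{\omega(Y^\pm)}{\omega(z)}\Big|\le CL\Big|\log\frac{1-U(Y^\pm)}{1-U(z)}\Big|\le CLt^{-\kappa_0/4}.
\]
Since $J^\pm=\omega(z)/u^\pm_y(Y^\pm)$, the lemma follows.
\end{proof}

\noindent{\bf Regularity at the wall.} In the variable $\eta=U(t,z)$, the vorticity $w=\omega/J$ solves Crocco's equation
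\begin{equation}\label{crocco}
Dw=w^2w_{\eta\eta},\qquad D=\p_t+\eta\p_x,
\end{equation}
with $w_\eta=0$ on the wall. This equation is invariant under
\[
(t,x,\eta)\mapsto(t_0+\rho^2t,\ x_0+\rho^3x+\rho^2\eta_0t,\ \eta_0+\rho\eta).
\]
Let $\cQ_\rho(t_0,x_0,\eta_0)$ be the image of $(-1,0]\times(-1,1)^2$ under this map, and $\cQ_\rho=\cQ_\rho(0)$. These maps move the wall, so we work in $\{\eta\ge-d\}$ with $d\ge0$ arbitrary, and intersect all cylinders with this set.

We use the interior estimate of Golse, Imbert, Mouhot and Vasseur \cite[Theorem 3 of the arXiv version]{GIMV}. \emph{If $f$ is a weak solution of $Df=(Af_\eta)_\eta+Bf_\eta+S$ in the full cylinder $\cQ_1$, with measurable coefficients, $\Lambda^{-1}\le A\le\Lambda$ and $|B|\le\Lambda$, then}
\[
\|f\|_{C^{\alpha_0}(\cQ_{1/2})}\le C\big(\|f\|_{L^2(\cQ_1)}+\|S\|_{L^\infty(\cQ_1)}\big),
\]
\emph{where $\alpha_0>0$ and $C$ depend only on $\Lambda$.}

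\begin{lemma}\label{holder}
Let $f$ be a classical solution of $Df=af_{\eta\eta}+S$ in $\cQ_1$, with $f_\eta=0$ on the wall, $\Lambda^{-1}\le a\le\Lambda$ and $|f|+|S|\le\Lambda$. Assume either that $|a_\eta|\le\Lambda$, or that $f>0$, $a=f^2$ and $S=0$. Then $\osc_{\cQ_\rho}f\le C\rho^{\alpha_1}$ for $\rho\le1$, where $\alpha_1>0$ and $C$ depend only on $\Lambda$.
\end{lemma}

\begin{proof}
In the first case $Df=(af_\eta)_\eta-a_\eta f_\eta+S$. In the second case $D(1/f)=(a(1/f)_\eta)_\eta$. So on cylinders in $\cQ_1$ which do not meet the wall,
\begin{equation}\label{int}
\osc_{\cQ_{\vartheta\rho}(\mathbf p)}f\le C\vartheta^{\alpha_0}\Big(\osc_{\cQ_\rho(\mathbf p)}f+\rho^2\|S\|_\infty\Big),\qquad 0<\vartheta\le1.
\end{equation}
Let now $d=0$. We claim that there are $\vartheta,c_0\in(0,1)$ such that
\begin{equation}\label{bdry}
\osc_{\cQ_{\vartheta\rho}}f\le(1-c_0)\osc_{\cQ_\rho}f+C\rho^2\|S\|_\infty .
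\end{equation}
The linear equation and \eqref{int} are preserved by scaling and by affine changes of $f$. We may thus assume that $\rho=1$, $\inf f=0$, $\sup f=1$ and $f(-\frac12,-\frac18,\frac12)\ge\frac12$. We may also assume $\|S\|_\infty\le c_0$, since otherwise \eqref{bdry} is trivial. For $-\frac12\le t\le0$ put
\[
\Psi=\rho_0^2-(\eta+t)^2-e^{K(t+1/2)}(x+t^2/2)^2,\qquad \Phi=e^{-K'(t+1/2)}\Psi^2 .
\]
By \eqref{int} we can fix $\rho_0\le\frac14$ so that $f\ge\frac14\ge\Phi$ on $\{\Psi\ge0,\ t=-\frac12\}$. Take $K=2\Lambda/\rho_0^2$. In the tube $\{\Psi\ge0\}$,
\[
D\Psi-a\Psi_{\eta\eta}\le-K\big(\rho_0^2-(\eta+t)^2-\Psi\big)+C|\eta+t|+2\Lambda\le K\Psi+C|\eta+t| .
\]
Hence, for $K'$ large,
\[
e^{K'(t+1/2)}(D\Phi-a\Phi_{\eta\eta})\le(2K-K')\Psi^2+C\Psi|\eta+t|-8a(\eta+t)^2\le0 .
\]
On the wall $\Psi_\eta=-2t\ge0$, so $\Phi_\eta\ge0$. The maximum principle in the tube gives $f+c_0(t+1)\ge\Phi$. Choose $c_0$ and $\vartheta$ so small that $\cQ_\vartheta$ lies in the tube and $\Phi\ge2c_0$ there. Then $f\ge c_0$ on $\cQ_\vartheta$, which proves \eqref{bdry}. Iteration gives the lemma when $d=0$.

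If $d\ge\frac14$, then \eqref{int} suffices. Otherwise $\cQ_\rho\subset\cQ_{2\rho}(0,0,-d)\subset\cQ_1$ for $d\le\rho\le\frac14$, which gives the result for these $\rho$. For $\rho<d$ we then apply \eqref{int} in $\cQ_d$.
\end{proof}

\begin{lemma}\label{grad}
Let $w$ solve \eqref{crocco} in $\cQ_1$, with $w_\eta=0$ on the wall and $\Lambda^{-1}\le w\le\Lambda$. Assume that $\p_t^j\p_x^i\p_\eta^lw$ is continuous for $2j+i+l\le4$. Then $|w_\eta(0)|+|w_{\eta\eta}(0)|\le C(\Lambda)$.
\end{lemma}

\begin{proof}
It is enough to bound $W=|w_{\eta\eta}|^{1/2}+|w_x|^{1/3}$ at the origin. Indeed, the bound then applies at $(0,0,\eta)$ for $0\le\eta\le\frac12$, and $w_\eta$ is estimated by interpolation.

We use a doubling argument, as in \cite{PQS}. Suppose that $W(0)\to\infty$ along a sequence of solutions. Starting from $\mathbf p=0$, replace $\mathbf p$ by a point of $\cQ_{1/W(\mathbf p)}(\mathbf p)$ where $W>2W(\mathbf p)$, as long as there is one. The total displacement is $O(1/W(0))$, and the process stops because $W$ is locally bounded. Rescale the last cylinder to $\cQ_1$. We obtain solutions with $W(0)=1$ and $W\le2$. Moreover $\osc_{\cQ_1}w\to0$, by the second case of Lemma \ref{holder} applied in $\cQ_{1/2}(\mathbf p)$ before rescaling.

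For these solutions $w_\eta$, $w_x$ and $w_t$ are uniformly bounded. Both $f=w_t$ and $f=w_x$ satisfy the Neumann condition and
\[
Df=w^2f_{\eta\eta}+2ww_{\eta\eta}f .
\]
By the first case of Lemma \ref{holder}, for every $\rho\le1$,
\[
|w_t(0)|+|w_x(0)|\le C\rho^{\alpha_1}+C\rho^{-3}\osc_{\cQ_1}w .
\]
So $w_x(0)$ and $w_t(0)=(w^2w_{\eta\eta})(0)$ tend to zero. This contradicts $W(0)=1$.
\end{proof}

\begin{proof}[{\bf End of proof of Proposition \ref{unif}}]
For $t\le T_1$ we use Proposition \ref{local}. Fix $(t_0,x_0,z_0)$ with $t_0\ge T_1$, and put
\[
\eta_0=U(t_0,z_0),\qquad w_*=\omega(t_0,z_0),\qquad \ell=c\sqrt{t_0}/L(t_0)
\]
with $c$ small. Let $w^s(t,\eta)=\omega$ be the shear vorticity in Crocco variables. Then $w^s_\eta=\beta$ and $\p_t\log w^s=\beta_z$. By Lemmas \ref{lemshear} and \ref{compare},
\[
w\approx w^s\approx w_*\qquad\text{for } t_0-\ell^2\le t\le t_0,\quad |\eta-\eta_0|\le w_*\ell,\quad \eta\ge0 .
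\]
In particular this region stays below $\eta=1$. Lemma \ref{grad} applies to
\[
w_*^{-1}w(t_0+\ell^2t,\ x_0+w_*\ell^3x+\ell^2\eta_0t,\ \eta_0+w_*\ell\eta).
\]
It gives $|w_\eta|\le C/\ell$ and $|\omega w_{\eta\eta}|\le C/\ell^2$ at our point. Since $w_\eta=\beta/J-q_z/J^2$ and $\omega\p_\eta=\p_z$, we obtain $|q_{zz}|\le CL^2/\tau$. Finally $\|q_z\|_\infty^2\le4\|q\|_\infty\|q_{zz}\|_\infty$, and \eqref{point} holds with $\kappa=\kappa_0/10$.
\end{proof}

\section{Existence of the solution}\label{sec5}

\begin{proposition}\label{global}
For every $\mu>-\frac12$ we have $T^*=\infty$, and for all $T$
\[
\sup_{[0,T]}\tn q_m^2+\sum_{|\alpha|\le m}\int_0^T\|\p_z\Gamma^\alpha q\|^2_{L^2_\mu}\,dt\le C_T\|q_0\|^2_{H^m_\mu}.
\]
\end{proposition}

\begin{proof}
We work on $[0,\min\{T,T^*\})$. Equation \eqref{qeq} reads
\begin{equation}\label{nondiv}
q_t+Uq_x=J^{-2}q_{zz}-2J^{-3}q_z^2+\beta(1+J^{-2})q_z+\beta_z(J-J^{-1}).
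\end{equation}
By \eqref{point}, $g=q_x$ satisfies the Neumann condition and
\begin{equation}\label{qx}
g_t+Ug_x=J^{-2}g_{zz}+O(1)g_z+O(1)g,
\end{equation}
with coefficients bounded uniformly in time. The function $g=zq_z$ satisfies the Neumann condition and an equation of the same form, with an additional source $O(1+|q_x|)$. By the maximum principle both functions are bounded. Thus $q$ is bounded in $W^{1,\infty}$ in the coordinates $(x,\zeta)$, $\zeta=\log(1+z)$.

Denote by $\cM_n$ any finite sum of terms
\[
\Phi(t,z,q)\prod_{j=1}^N\p_{x,\zeta}^{\alpha_j}q,\qquad N\ge1,\qquad \sum_j(|\alpha_j|-1)_+\le n-1,
\]
with bounded $\Phi$. By \eqref{GN}, $\|\cM_n\|_{L^2_\mu}\le C\|q\|_{H^n_\mu}$. Eliminating time derivatives with \eqref{nondiv}, we see by induction that a derivative of $q$ of order $n$, with $\p_t$ counted twice, is an $\cM_n$, and that
\begin{equation}\label{top}
\p_t^{m/2}q=J^{-m}\p_z^mq+\cM_{m-1},\qquad \p_z\p_t^{m/2}q=J^{-m}\p_z^{m+1}q+\cM_m .
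\end{equation}
By \eqref{conormal} and interpolation, $E_m(q)\approx\|q\|_{H^m_\mu}^2\approx\tn q_m^2$.

Apply the energy inequality \eqref{energyG} with $f=q$, $a=J^{-2}$ and $b=\beta(1+J^{-1})$. Each term in the commutators either has total order at most $m$, or has total order $m+1$ and at least two differentiated factors. Since $\cM_n\cM_{n'}=\cM_{n+n'-1}$, all these terms are of type $\cM_m$. Therefore
\[
\frac d{dt}E_m(q)+c\sum_{|\alpha|\le m}\|\p_z\Gamma^\alpha q\|_{L^2_\mu}^2\le C_TE_m(q).
\]
Gronwall's inequality gives the estimate, and Proposition \ref{local} then excludes $T^*\le T$.
\end{proof}

With Lemma \ref{change}, this proves the existence part of Theorem \ref{thm1}. By \eqref{point} we have $Y\approx z$ and $|\int_z^Y|\beta|\,dz'|\le CL\|q\|_\infty\le C\tau^{-\kappa}$. Hence
\begin{equation}\label{between}
\omega(t,z')\approx\omega(t,z)\quad\text{for $z'$ between $z$ and $Y$},
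\end{equation}
and \eqref{ratio} follows from $u_y(Y)=\omega(z)/J$.

\section{Uniqueness and stability}\label{sec6}

\noindent{\bf Bounded time intervals.} Let $u$ be any solution with $u-u^s\in L^\infty([0,T];X^m_\lambda)$. The Sobolev embedding and $|v|\le Cy$ give
\[
|u_{yt}|=|u_{yyy}-uu_{xy}-vu_{yy}|\le C\jb y^{-k}.
\]
If $u$ agrees with our solution at some time, it therefore satisfies $\inf\jb y^ku_y>0$ a little longer. Lemma \ref{change} and the $L^2_\mu$ estimate for \eqref{diff} show that the two solutions still agree. This proves uniqueness. Estimate \eqref{stabT} follows from Lemma \ref{change} and Propositions \ref{local} and \ref{global}.

\smallskip\noindent{\bf The linearized equation.} We now study weak solutions of
\begin{equation}\label{lin}
f_t+Uf_x=\p_z(f_z+2\beta f+R),\qquad (f_z+R)|_{z=0}=0 .
\end{equation}
The weights $\varrho=r^{\lambda+1}\omega$ and $\varrho=r^\mu$ satisfy $|\varrho_z|\le CL\varrho/r$ and $|\varrho_t|\le CL^2\varrho/r^2$. So for both of them
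\begin{equation}\label{E}
\frac d{dt}\|\varrho f\|^2+\|\varrho f_z\|^2\le CL^2\|r^{-1}\varrho f\|^2+C\|\varrho R\|^2 .
\end{equation}
Put
\[
N_\sigma(t)^2=\|(\varrho f)(0)\|^2+\int_0^t\tau_s^{-2\sigma}\|(\varrho R)(s)\|^2\,ds .
\]

\begin{proposition}\label{linear}
For every $\epsilon\in(0,1)$ we have
\begin{equation}\label{strong}
\|(\varrho f)(t)\|\le C_\epsilon\tau^{\sigma+\epsilon}N_\sigma(t)
\end{equation}
in each of the following cases:
\begin{itemize}
\item[(a)] $\varrho=r^{\lambda+1}\omega$, $0<\lambda<k-\frac12$ and $\sigma=(\frac\lambda2-\frac34)_+$;
\item[(b)] $\varrho=r^\mu$, $\frac12<\mu\le1$ and $\sigma=\frac\mu2-\frac14$.
\end{itemize}
In case {\rm(a)} we also have
\begin{equation}\label{weak}
\|r^\lambda\omega\,\p_z^{-1}f(t)\|\le C_\epsilon\,\theta_\lambda(\tau)N_{\sigma-\epsilon}(t).
\end{equation}
\end{proposition}

\begin{proof}
First let $R=0$, and write $f(t)=S(t,s)f(s)$. For fixed $(t,z)$ the operator $U\p_x$ is skew-adjoint on $L^2_x$. By Kato's inequality, $\|f\|_{L^2_x}$ is a subsolution of
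\[
n_t=\p_z(n_z+2\beta n),\qquad n_z|_{z=0}=0 .
\]
So $\|f\|_{L^2_x}\le n$ for $t\ge s$, where $n$ is the solution with $n(s)=\|f(s)\|_{L^2_x}$.

Because $\omega_t=\omega_{zz}$, the function $h=\omega\p_z^{-1}n$ solves $h_t=h_{zz}$ with $h|_{z=0}=0$. (The inverse substitution $n=(h/\omega)_z$ is the good unknown of \cite{AWXY,MW}.) In case (a), Lemma \ref{heat} and \eqref{fh} give
\begin{align}
\|r^\lambda\omega\,\p_z^{-1}f(t)\|&\le C\theta_\lambda(\tau/\tau_s)\|(\varrho f)(s)\|,\label{S1}\\
\|(\varrho f)(t)\|&\le CL^3(\tau/\tau_s)^\sigma\|(\varrho f)(s)\|.\label{S2}
\end{align}
In case (b), conservation of $\int n\,dz$ gives $\|f(t)\|_{L^1_zL^2_x}\le B:=C\tau_s^{-\sigma}\|(\varrho f)(s)\|$. Nash's inequality gives $\|f\|^2\le C\|f_z\|^{2/3}B^{4/3}$. By \eqref{E},
\[
\frac d{dt}\|\varrho f\|^2\le-\tau^\mu\|f_z\|^2+CL^2\tau^{\mu-1}\|f\|^2\le CL^3\tau^{2\sigma-1}B^2,
\]
so \eqref{S2} holds in this case too.

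For general $R$ we use a splitting in the spirit of \cite{GMM}. Let $g$ solve \eqref{lin} with $g(0)=0$ and with the term $KL^2\tau^{-1}g$ added to the left side. If $K$ is large, the computation leading to \eqref{E} gives
\[
\|(\varrho g)(t)\|\le C\tau^{\sigma'}N_{\sigma'}(t),\qquad \sigma'\ge-1 .
\]
Moreover
\[
f(t)=S(t,0)f(0)+g(t)+K\int_0^tL(s)^2\tau_s^{-1}S(t,s)g(s)\,ds .
\]
With $\sigma'=\sigma$ and \eqref{S2} we obtain \eqref{strong}. With $\sigma'=\sigma-\epsilon$, \eqref{S1} and $\theta_\lambda(\tau/\tau_s)\tau_s^\sigma\le\theta_\lambda(\tau)$, we obtain \eqref{weak}.
\end{proof}

\begin{lemma}\label{absorb}
Suppose that $f$ solves \eqref{lin}, satisfies \eqref{strong} for some $\sigma\ge0$ and all small $\epsilon$, and that
\begin{equation}\label{small}
\|\varrho R\|\le C\tau^{-\kappa}\big(\|\varrho f_z\|+\tau^{-1/2}\|\varrho f\|\big).
\end{equation}
Then there is $T_0$, depending only on the constants, such that
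\[
N_{\sigma-\kappa/2}(\infty)^2+\int_0^\infty\tau^{-2\sigma-\kappa}\|\varrho f_z\|^2dt\le CN_\sigma(T_0)^2 .
\]
\end{lemma}

\begin{proof}
Multiply \eqref{E} by $\tau^{-2\sigma-\kappa}$ and use \eqref{strong} with $\epsilon=\kappa/4$. This gives
\[
\int_0^T\tau^{-2\sigma-\kappa}\big(\|\varrho f_z\|^2+\tau^{-1}\|\varrho f\|^2\big)dt\le CN_\sigma(T)^2 .
\]
By \eqref{small}, $N_{\sigma-\kappa/2}(T)^2\le CN_\sigma(T)^2$. On the other hand
\[
N_\sigma(T)^2\le N_\sigma(T_0)^2+T_0^{-\kappa}N_{\sigma-\kappa/2}(T)^2 .
\]
Take $T_0$ large and let $T\to\infty$.
\end{proof}

\begin{proof}[{\bf End of proof of Theorem \ref{thm1}}]
By \eqref{diff}, $f=q^1-q^2$ solves \eqref{lin} with
\[
R=(a-1)f_z+\big(a_z+\beta(a-1)\big)f,\qquad a=(J^1J^2)^{-1}.
\]
Estimate \eqref{point} gives \eqref{small}. We take $\varrho$ and $\sigma$ as in case (a). The $L^2_\mu$ energy estimate for \eqref{diff}, with $\mu=\lambda+1-k$, gives $N_\sigma(T_0)\le C\|f(0)\|_{L^2_\mu}$. By Lemma \ref{absorb}, \eqref{weak} and Lemma \ref{change},
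\[
\|r^\lambda\omega(P^1-P^2)\|\le C\theta_\lambda(\tau)\|u_0^1-u_0^2\|_{X^0_\lambda}.
\]
Finally, by \eqref{ratio} and \eqref{between},
\begin{equation}\label{uP}
|(u^1-u^2)(Y^1)|=|u^2(Y^2)-u^2(Y^1)|\approx\omega|P^1-P^2|.
\end{equation}
The change of variable $y=Y^1$ yields \eqref{stab}.
\end{proof}

\section{Decay in Sobolev space and optimality}\label{sec7}

\noindent{\bf Data with zero mean.} The next result extends case (a) beyond $\lambda=k-\frac12$. It concerns only $k<2$.

\begin{proposition}\label{zero}
Let $k-\frac12<\lambda<\frac32$ and $\int_0^\infty f(0,x,z)\,dz=0$. Then \eqref{strong} holds with $\varrho=r^{\lambda+1}\omega$ and $\sigma=0$.
\end{proposition}

\begin{proof}
We take the Fourier transform in $x$ and fix $\xi\ne0$. The estimates of Section \ref{sec6} for \eqref{lin} hold for each $\xi$, with the same proofs and uniform constants. Fix $\delta>0$, and put $\Theta=(1+T)^\delta$ and $N=N_0(T)$. It suffices to show $\|f(T)\|_\lambda\le C\Theta^{13}N$. Bounded $T$ are covered by \eqref{E}. So we assume that $\Theta$ exceeds each of the finitely many quantities $CL(T)^n$ which occur below.

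Let $p=(3-k)/2\in(\frac12,1)$. Let $t_1\le t_2$ be the times at which $|\xi|\tau^p$ equals $\Theta^{-1}$ and $\Theta^7$, each replaced by the nearest point of $[0,T]$. Then $1+t_2\le\Theta^{16}(1+t_1)$.

\emph{Step 1: $0\le t\le t_1$.} Let $V$ be the shear flow with initial value $z/\jb z$. It satisfies \eqref{shear} with exponent $3$, so case (a) applies to $V$ with the weights $\lambda$ and $\frac12$. We have
\begin{equation}\label{VU}
|\p_z^j(V-U)|\le Cr^{1-k-j},\qquad j\le2 .
\end{equation}
For $t\le1$ this follows from Peetre's inequality. For $t\ge1$, cut the odd initial value of $V-U$ smoothly between $|z'|=r/4$ and $r/2$. The outer part satisfies the bound. The inner part has $L^1$ norm $O(r^{2-k})$, and $|\p_z^j\cG_t(z-z')|\le Cr^{-1-j}$ on its support.

Integrating \eqref{lin}, we see that $h=\omega\p_z^{-1}f$ solves
\[
h_t+i\xi(Uh-U_z\p_z^{-1}h)=h_{zz}+\omega R .
\]
We may replace $U$ by $V$ on the left if we add to the right side
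\[
\mathcal E=i\xi\big((V-U)h-(V-U)_z\,\p_z^{-1}h\big).
\]
Note that $\mathcal E|_{z=0}=0$, and $|\mathcal E|_{1/2}\le C|\xi|\tau^{p-1}|h|_{1/2}$ by \eqref{VU} and \eqref{hardy}. Thus $(h/V_z)_z$ solves \eqref{lin} for the shear flow $V$, with $\omega R/V_z$ in place of $R$ and with the additional source $(\mathcal E/V_z)_z$. The zero mean condition and \eqref{hardy} give $|h(0)|_\lambda\le C\|f(0)\|_\lambda$.

We apply \eqref{strong} with weight $\lambda$ to the part generated by $h(0)$ and $R$, and \eqref{S2} with weight $\frac12$ to the Duhamel integral of the additional source. Using \eqref{fh} for $V$ and $r\ge\sqrt\tau$, we get
\[
|h(t)|_{1/2}\le\Theta\,\tau^{\frac14-\frac\lambda2}N+CL^5|\xi|\int_0^t\tau_s^{p-1}|h(s)|_{1/2}\,ds .
\]
Here $p>\frac\lambda2-\frac14$, and $|\xi|\tau^p\le\Theta^{-1}$ if $t>0$. So the integral can be absorbed in $\sup\tau^{\lambda/2-1/4}|h|_{1/2}$. By \eqref{fh}, $\|f\|_{1/2}\le\Theta^2\tau^{1/4-\lambda/2}N$ on $[0,t_1]$.

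\emph{Step 2: $t_1\le t\le t_2$.} We use case (a) for $U$ with weight $\frac12$, namely \eqref{S2} for $f(t_1)$ and \eqref{strong} for the source $R\mathbf 1_{t>t_1}$. Since $1+t_2\le\Theta^{16}(1+t_1)$, we obtain $\|f\|_{1/2}\le\Theta^{12}\tau^{1/4-\lambda/2}N$ on $[0,t_2]$. As $\lambda-1<\frac12$, it follows that
\[
\|r^{-1}\varrho f\|=\|f\|_{\lambda-1}\le\Theta^{12}\tau^{-1/2}N .
\]
Then \eqref{E} gives $\|f\|_\lambda\le\Theta^{13}N$ on $[0,t_2]$.

\emph{Step 3: $t_2<t\le T$.} Now $|\xi|\tau^p\ge\Theta^7$. We add a cross term to the energy, as in the hypocoercivity method \cite{V}. Put
\[
F=\varrho f,\qquad \ell=\sqrt\tau/\Theta,\qquad \mathcal D=\|\varrho f_z\|^2+\|\varrho R\|^2+L^2\|F/r\|^2 .
\]
Then $F_t+i\xi UF=G_z+H$, where $G=\varrho(f_z+2\beta f+R)$ and $H=\varrho_tf-\varrho_zG/\varrho$, and
\[
\|F_z\|^2+\|G\|^2+\ell^2\|H\|^2\le C\mathcal D .
\]
Let $\chi\in[0,1]$ be a smooth function of $z/\sqrt\tau$, equal to $1$ for $\ell\le z\le\Theta\sqrt\tau$ and supported in $\ell/2\le z\le2\Theta\sqrt\tau$, with $|z\chi_z|\le C$. Write $F^+(z)=F(z+\ell)$, and likewise $U^+$. Define
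\[
\phi=\frac{\chi}{\xi\ell^2(U^+-U)},\qquad I=\operatorname{Im}\int_0^\infty\phi\,F^+\overline F\,dz .
\]
On the support of $\chi$, the bound $\omega\ge cr^{-k}$ gives
\[
|\xi|\ell^2(U^+-U)\ge c|\xi|\tau^p\Theta^{-3-k}\ge c\Theta^2 .
\]
With \eqref{logder}, this yields $|\phi|+\ell|\phi_z|+\ell^2|\phi_t|\le C\Theta^{-2}$. Differentiate $I$ and integrate by parts the terms containing $G_z$. Since $|\ell'|\le\ell^{-1}$ and $\Theta^{-2}\ell^{-2}=\tau^{-1}$,
\[
I'=-\ell^{-2}\operatorname{Re}\int\chi F^+\overline F\,dz+O\big(\mathcal D+\tau^{-1}\|F\|^2\big).
\]
From $\|F^+-F\|\le\ell\|F_z\|$ we get
\[
\int_0^{\Theta\sqrt\tau}|F|^2dz\le6\operatorname{Re}\int\chi F^+\overline F\,dz+5\ell^2\|F_z\|^2 .
\]
Consequently $\Theta^2\|F/r\|^2\le-6I'+C\mathcal D+C\tau^{-1}\|F\|^2$. Divide by $\Theta$ and add \eqref{E}. Since $\Theta\ge CL^2$,
\[
\frac d{dt}\big(\|F\|^2+6\Theta^{-1}I\big)\le C\|\varrho R\|^2+C\Theta^{-1}\tau^{-1}\|F\|^2 .
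\]
As $|I|\le C\Theta^{-2}\|F\|^2$ and $\Theta^{-1}\log(1+T)\le1$, Gronwall's inequality ends the proof.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm2}}]
By Lemma \ref{change}, $q_0\in H^m_\mu$ with $\mu=\lambda+1-k>\frac12$, and $\int q_0\,dz=0$. The $L^2$ bounds below carry the factor $\|q_0\|_{H^m_\mu}\le C\|\tilde u_0\|_{X^m_\lambda}$, which we omit.

\emph{Tangential derivatives.} For $0\le i\le m$, $f=\p_x^iq$ solves \eqref{lin} with
\[
R=\p_x^i\big((J^{-2}-1)q_z-\beta q^2/J\big).
\]
For fixed $(t,z)$, Moser's inequalities in $x$ give
\[
\|R\|_{L^2_x}\le C\|q\|_\infty\|f_z\|_{L^2_x}+C\big(\|q_z\|_\infty+|\beta|\|q\|_\infty\big)\|f\|_{L^2_x}.
\]
So \eqref{small} holds for each weight, and $N_\sigma(T_0)$ is bounded by Proposition \ref{global}. We apply Lemma \ref{absorb} together with
\begin{itemize}
\item case (a), for a weight in $(\frac32,k-\frac12)$, if $k>2$;
\item case (a), for a weight slightly below $\frac32$, if $k=2$;
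\item Proposition \ref{zero}, for a weight slightly below $\min\{\lambda,\frac32\}$, if $k<2$.
\end{itemize}
Using \eqref{weak} in the first two cases and \eqref{fh} with weight $0$ in the third, we obtain
\begin{equation}\label{t1}
\|\omega\p_x^iP\|\le C\tau^{-\gamma},\qquad \|\omega\p_x^iq\|\le C\tau^{-\gamma-1/5}.
\end{equation}
Case (b), with exponent $\min\{\mu,1\}$, gives in the same way
\begin{equation}\label{t2}
\|\p_x^iP\|_{L^\infty_zL^2_x}\le C_\epsilon\tau^\epsilon,\qquad \|\p_x^iq\|\le C\tau^{-1/5},\qquad \int_0^\infty\|\p_x^iq_z\|^2dt\le C .
\end{equation}

\emph{Normal derivatives.} Recall that $\|g\|_\infty\le C(\|g\|+\|g_x\|+\|g_z\|+\|g_{xz}\|)$. By \eqref{t2}, every interval of length one contains a time at which $\|q_x\|_\infty\le C$. By \eqref{qx}, $q_x$ is bounded for all time. We can therefore use the calculus of the terms $\cM_n$ with $(x,z)$ in place of $(x,\zeta)$, and the constants are now uniform in time.

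Let $\varrho=1$ or $\varrho=\omega$, so that $|\varrho_t|+|\varrho_z|\le C\varrho$. Put
\[
A=\sum_{|\alpha|\le m}\|\varrho\p_{x,z}^\alpha q\|,\qquad A_0=\|\varrho q\|+\|\varrho\p_x^mq\|,\qquad g=\p_t^{m/2}q .
\]
Then $g_t+Ug_x=\p_z(J^{-2}g_z+\cM_m)+\cM_m$, with zero flux at the wall. By \eqref{top},
\[
\frac d{dt}\|\varrho g\|^2+\|\varrho g\|^2+c\|\varrho\p_z^{m+1}q\|^2\le CA^2 .
\]
By \eqref{pure} and interpolation, $A\le\delta\|\varrho\p_z^{m+1}q\|+C_\delta A_0$. Hence
\[
\frac d{dt}\|\varrho g\|^2+\|\varrho g\|^2\le CA_0^2 .
\]
Also $A\le C(\|\varrho g\|+A_0)$, by \eqref{top} and \eqref{pure}. So $A$ inherits the decay of $A_0$:
\begin{equation}\label{t3}
\|\omega\p^\alpha q\|\le C\tau^{-\gamma-1/5},\qquad \|\p^\alpha q\|\le C\tau^{-1/5},\qquad |\alpha|\le m .
\end{equation}

\emph{Return to the variables $(x,y)$.} The derivatives $\p_y$ and $\p_x$ become $J^{-1}\p_z$ and $\p_x-J^{-1}P_x\p_z$. By induction, for $|\alpha|\le m$ the difference $(\p^\alpha u)(x,Y)-(\p^\alpha U)(z)$ is a sum of terms
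\[
\Phi(J)\,\p_z^n\omega\prod_{j=1}^N\p^{\alpha_j}P,\qquad N\ge1,\quad |\alpha_j|\ge1,\quad n+\sum_j(|\alpha_j|-1)\le m-1 .
\]
A new factor $P_x$ always comes with a derivative $\p_z$. So each term either has the form $\Phi(J)\omega\p_x^iP$, or has $n\ge1$, or has a factor $\p^{\alpha'}q$. Terms of the first kind are $O(\tau^{-\gamma})$ in $L^2$ by \eqref{t1}.

In the other terms, we estimate $\omega$ times the factor of highest order in $L^2$. The remaining factors have $|\alpha_j|\le m/2$, and we estimate them in $L^\infty$. By \eqref{logder} and \eqref{t1}--\eqref{t3}, the result is $O(\tau^{-\gamma-1/5+m\epsilon})$. Finally, \eqref{between} gives $|\p^\alpha U(z)-\p^\alpha U(Y)|\le C\omega|P|$. Since $dy=J\,dz$, the theorem follows.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm3}}]
(i) Since $0\le U\le1$, the energy estimate for \eqref{diff} with weight $\jb z^{-1}$ can be localized to $x_0+t<x<x_1$. Thus a solution which initially agrees, for $x_0<x<x_1$, with a shear flow satisfying \eqref{shear} agrees with it for $x_0+t<x<x_1$.

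For $T\ge4$, multiply $y^{1-2\lambda}$ by a nonnegative cutoff which equals $1$ on $[1,\sqrt T]$, is supported in $[\frac12,2\sqrt T]$, and is uniformly smooth in $\log y$. Normalize the product in $H^{m+3}_\lambda(\R_+)$ and call it $h_T$. Then
\[
\int_0^\infty yh_T\,dy\ge c\Big(\int_1^{\sqrt T}y^{2-2\lambda}dy\Big)^{1/2}\ge cT^{3/4}d_\lambda(T).
\]
The Dirichlet kernel $\cG_T(y-y')-\cG_T(y+y')$ is at least $cy'/T$ for $\sqrt T\le y\le2\sqrt T$ and $y'\le2\sqrt T$. Hence $\|e^{T\p_y^2}h_T\|_{L^2(\R_+)}\ge c\,d_\lambda(T)$.

Choose $T_n\to\infty$ with $\varphi(T_n)\le4^{-n}$, and $\chi\in C_c^\infty(\R)$ equal to $1$ on $[-2,2]$. Put
\[
\tilde u_0=\delta'\sum_{n\ge1}2^{-n}T_n^{-1/2}\chi\Big(\frac{x-x_n}{T_n}\Big)h_{T_n}(y),
\]
where the $x_n$ make the supports disjoint. For small $\delta'$ this datum is admissible and has norm at most $\delta$. At time $T_n$ the solution coincides with a shear flow for $|x-x_n|\le T_n$. So $\|(u-u^s)(T_n)\|\ge c\delta'2^{-n}d_\lambda(T_n)$, which proves (i).

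(ii) Here $P|_{t=0}$ has compact support, so Proposition \ref{global} applies with $\mu=1$. The function $P_\infty(t,x)=\int_0^\infty q\,dz$ is $C^1$ in $t$ with values in $L^2_x$, and $P_\infty(0)=0$. By \eqref{qeq} and the substitution $y=Y$,
\[
\p_tP_\infty|_{t=0}=-\p_x\int_0^\infty U(0,z)q_0\,dz=-\p_x\int_0^\infty\tilde u_0\,dy\not\equiv0 .
\]
So $P_\infty(t)\ne0$ for small $t>0$. As $P(t,\cdot,z)\to P_\infty(t)$ in $L^2_x$ and $\omega\approx\jb z^{-k}$, we have $\omega P\notin L^2_{k-1/2}$. We conclude by \eqref{uP} with $u^2=u^s$.
\end{proof}

\appendix
\section{Some inequalities}\label{appA}

Hardy's inequality reads
\begin{equation}\label{hardy}
\|r^{a-1}\p_z^{-1}f\|\le C_a\|r^af\|\qquad\text{if $a<\tfrac12$, or if $a>\tfrac12$ and $\textstyle\int_0^\infty f\,dz=0$}.
\end{equation}
By scaling, $C_a$ does not depend on $t$. On a unit square we use the classical inequalities
\begin{align}
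\|fg\|_{L^2}&\le C\|f\|_{H^n}\|g\|_{H^{n'}},\qquad n,n'\ge0,\quad n+n'\ge2,\label{prod}\\
\|f\|_{H^n}&\le C\big(\|f\|_{L^2}+\|\p_1^nf\|_{L^2}+\|\p_2^nf\|_{L^2}\big),\label{pure}\\
\Big\|\prod_j\p^{\alpha_j}f\Big\|_{L^2}&\le C(\|f\|_{W^{1,\infty}})\|f\|_{H^n},\qquad\sum_j(|\alpha_j|-1)_+\le n-1.\label{GN}
\end{align}
The last one follows from the Gagliardo--Nirenberg inequality for $\nabla f$. They can be summed over squares with any weight whose logarithm is Lipschitz. With $\zeta=\log(1+z)$,
\[
\|f\|_{H^n_\mu}^2\approx\sum_{|\alpha|\le n}\int e^{(2\mu+1)\zeta}|\p_{x,\zeta}^\alpha f|^2\,dxd\zeta .
\]
So for $f\in H^2_\mu$, the function $\jb z^{\mu+1/2}f$ is bounded and tends to zero at infinity. Also, by \eqref{pure},
\begin{equation}\label{conormal}
\|f\|_{H^n_\mu}\le C\sum_{i+l\le n}\|\p_x^i(z\p_z)^lf\|_{L^2_\mu}+C\|\p_z^nf\|_{L^2(z<1)} .
\end{equation}

\begin{lemma}\label{heat}
Let $\lambda\ge0$, $h_t=h_{zz}$ and $h|_{z=0}=0$. Then for $0\le s\le t$,
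\[
\|(r^\lambda h)(t)\|\le C\theta_\lambda(\tau/\tau_s)\|(r^\lambda h)(s)\|,\qquad |h(t)|_\lambda\le C\theta_\lambda(\tau/\tau_s)|h(s)|_\lambda .
\]
\end{lemma}

\begin{proof}
By scaling we take $s=0$, and we extend $h$ oddly. By Peetre's inequality, convolution with $\cG_t$ is bounded on $L^2(r^{2a}dz)$ uniformly in $t$. This settles the case $t\le1$. For $t\ge1$ we cut $h(0)$ smoothly between $\sqrt\tau$ and $2\sqrt\tau$. The same remark settles the outer part, on whose support $r\approx\jb z$. By oddness, the $j$-th derivative of the evolution of the inner part is bounded by
\[
Ct^{-1-\frac j2}e^{-z^2/16t}\int_0^{2\sqrt\tau}z'|h(0,z')|\,dz'\le Ct^{-\frac14-\frac{\lambda+j}2}e^{-z^2/16t}\,\theta_\lambda(\tau)\|\jb z^\lambda h(0)\| .
\]
Taking $j=0,1$ completes the proof.
\end{proof}

\section{The existence of local solutions}\label{appB}

We prove Proposition \ref{local}. Time stays in a bounded interval. Consider \eqref{diff} with given coefficients such that $a\approx1$ and $b|_{z=0}=0$. Since $z\p_z\p_z=\p_z(z\p_z-1)$,
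\begin{gather*}
(\p_t+U\p_x)\Gamma^\alpha f=\p_z(a\p_z\Gamma^\alpha f+G_\alpha)-[\Gamma^\alpha,U]f_x,\\
G_\alpha=\p_t^j\p_x^i(z\p_z-1)^l(af_z+bf)-a\p_z\Gamma^\alpha f,
\end{gather*}
and the flux vanishes at $z=0$. Therefore
\begin{equation}\label{energyG}
\frac d{dt}E_n+c\sum_{|\alpha|\le n}\|\p_z\Gamma^\alpha f\|^2_{L^2_\mu}\le CE_n+C\sum_{|\alpha|\le n}\big(\|G_\alpha\|^2_{L^2_\mu}+\|[\Gamma^\alpha,U]f_x\|^2_{L^2_\mu}\big).
\end{equation}
Let $K_n$ be a bound for $1/a$ and for the norms of $\p_t^ja$ and $\p_t^jb$ in $H^{n-2j}$, $2j\le n$, on all unit squares in the coordinates $(x,\zeta)$.

\begin{lemma}\label{linloc}
For $n\in\{m-2,m\}$, regular solutions of \eqref{diff} satisfy
\[
\frac d{dt}E_n(f)\le C(K_n)\tn f_n^2,\qquad \tn f_n^2\le C(K_{n-1})E_n(f).
\]
Suppose that $K_m<\infty$, that $f(0)\in H^m_\mu$, and that the time derivatives at $t=0$ computed from the equation satisfy \eqref{compat}. Then there is a unique solution with $\tn f_m$ bounded and $\p_z\Gamma^\alpha f\in L^2_tL^2_\mu$ for $|\alpha|\le m$.
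\end{lemma}

\begin{proof}
Each commutator in \eqref{energyG} is a sum of products of a derivative of a coefficient and a derivative of $f$. Both orders are at most $n$, and their sum is at most $n+1$. So \eqref{prod} gives the first inequality.

Next, $f_{zz}=a^{-1}(f_t+Uf_x-a_zf_z-(bf)_z)$. Since $n\ge4$, \eqref{prod} gives for $2j\le n-2$
\[
\|\p_t^j\p_z^{n-2j}f\|_{L^2(z<1)}\le C(K_{n-1})\big(\|\p_t^{j+1}f\|_{H^{n-2j-2}_\mu}+\tn f_{n-1}\big).
\]
By \eqref{conormal} and descending induction on $j$, $\tn f_n\le C(K_{n-1})(E_n^{1/2}+\tn f_{n-1})$. Interpolation removes the last term.

A weak solution with $f\in C_tL^2_\mu$ and $f_z\in L^2_tL^2_\mu$ is obtained by adding a vanishing viscosity in $x$. Mollification in $x$ commutes with $U\p_x$, so the energy identity and uniqueness hold in this class. We obtain the derivatives $\Gamma^\alpha f$ one at a time, by applying the energy estimate to difference quotients. We proceed by increasing $|\alpha|$ and, for equal $|\alpha|$, by decreasing number of $x$-derivatives.

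At each stage the commutators are controlled in $L^2_tL^2_\mu$ by the earlier stages. Indeed, the derivatives of $a,b$ of order at most $m-2$ are bounded. Those of order $m-1$ and $m$ occur only when $|\alpha|\ge m-1\ge5$. By then the equation has given $f\in L^2_tH^3_\mu$, and \eqref{prod} applies.

For a quotient in time of $g=\Gamma^\alpha f$, $|\alpha|\le m-2$, we must also bound its initial value. By \eqref{compat}, the initial flux of $g$ vanishes at $z=0$, and its $z$-derivative is in $L^2_\mu$. The energy estimate for $g-g(0)$ then gives $\|g(h)-g(0)\|_{L^2_\mu}\le Ch$, as required.
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{local}}]
Let $\mathcal B$ be the set of $\tilde q$ with $\tn{\tilde q}_m\le B$ on $[0,T_1]$ and $\p_t^j\tilde q(0)=q_j$ for $2j\le m-2$. It is nonempty for $B$ large. To see this, multiply the $q_j\in H^{m-2j}_\mu$ by $e^{(\mu+1/2)\zeta}$ and extend them to the $(x,\zeta)$ plane. Then take $\sum_j\frac{t^j}{j!}\chi(t(1-\Delta))q_j$, where $\chi$ is a cutoff equal to $1$ near $0$, and divide by the weight again.

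By interpolation, $\|\p_t^j\tilde q(t)-q_j\|_{H^{m-1-2j}_\mu}\le CB\sqrt t$ on $\mathcal B$. So for $T_1$ small the coefficients
\[
a=(1+\tilde q)^{-2},\qquad b=\beta\big(1+(1+\tilde q)^{-1}\big)
\]
have $K_{m-1}$ bounded independently of $B$, and $K_m\le C(B)$. The solution $f$ of \eqref{diff} with $f(0)=q_0$ has the initial time derivatives $q_j$. By Lemma \ref{linloc}, $\tn f_m\le Ce^{C(B)t}$ with $C$ independent of $B$. Thus $\tilde q\mapsto f$ maps $\mathcal B$ into itself if $B$ is large and $T_1$ is small.

The difference of two images solves \eqref{diff} with an additional flux bounded by $C(B)|\tilde q^1-\tilde q^2|$. So for small $T_1$ the map is a contraction in $L^\infty([0,T_1];L^2_\mu)$, where $\mathcal B$ is closed. Its fixed point solves \eqref{qeq}. Uniqueness and the estimate for $q^1-q^2$ follow from Lemma \ref{linloc} with $n=m-2$.
\end{proof}

\end{document}
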